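\documentclass[11pt, a4paper, oneside]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Second order regularity for sign-changing solutions]{Sign-changing solutions of porous medium type equations: second order Sobolev regularity}
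\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider reaction diffusion equations $\p_tu=\Delta\phi(u)+f(u)$ whose diffusion coefficient vanishes like $|u|^{m-1}$, $m>1$. For bounded solutions of arbitrary sign we show that $\p_tu$ and $D^2\phi(u)$ are locally in $L^p$ for an explicit range of exponents $p>1$ that is independent of the dimension. If $m\geq(3+\sqrt5)/2$, this range is $p<m/(m-1)$ and it is optimal. For the porous medium equation we deduce an $L^p$ version of the B\'enilan--Crandall estimate. The proofs combine the dissipation in Kato's inequality with a rigidity result and an intrinsic covering argument.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the integrability of the highest order derivatives of weak solutions of
\begin{equation}\label{eq:main}
\p_tu=\Delta\phi(u)+f(u)\qquad\text{in }O,
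\end{equation}
where $O\subset\R\times\R^d$ is open, $d\ge1$, and $u$ may change sign. The functions $\phi$ and $f$ are defined on an open interval $I\ni0$. Throughout, $m>1$, $\phi(0)=f(0)=0$, $f$ is locally Lipschitz, and
\begin{equation}\label{eq:hyp}
\phi'(\rho)=|\rho|^{m-1}g(\rho),\qquad g\in W^{1,\infty}_\loc(I)\cap C^\infty(I\setminus\{0\}),\quad g>0.
\end{equation}
The model case is the porous medium equation, where $f=0$ and $\phi(u)=u^{[m]}:=|u|^{m-1}u$. Another example is the biofilm model of \cite{EPL01}, in the signed form studied by Lindemulder and Sonner \cite{LS23}. There $I=(-1,1)$, $\phi'(u)=|u|^b(1-|u|)^{-a}$ and $m=b+1$.

A basic question is whether weak solutions are strong, that is, whether $\p_tu$ and $D^2\phi(u)$ are functions, and to which $L^p$ spaces they belong. For non-negative solutions of the porous medium equation, the one-sided bounds of Aronson and B\'enilan \cite{AB79} are available. B\'enilan \cite{Be83} proved that such solutions satisfy $\p_tu,D^2u^m\in L^p_\loc$ for $p<1+1/m$; see also \cite{Ha89} for an $L^2$ estimate when $m$ is close to $1$. The one-sided bounds fail for solutions that change sign. What remains is the estimate $\|\p_tu(t)\|_{L^1}\lesssim t^{-1}\|u_0\|_{L^1}$ of B\'enilan and Crandall \cite{BC81}. It was extended to nonlinearities that satisfy a generalized homogeneity condition in \cite{CP82}, and the absence of a singular part in $\p_tu$ was shown in \cite{BG95}.

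Sobolev regularity without a sign condition was developed in \cite{Eb05,TT07,Ge21,GST20}, and for the biofilm equation in \cite{LS23}. The velocity averaging method of Gess, Sauer and Tadmor \cite{GST20} allows integrable source terms. It yields any number less than one of time derivatives of $u$, and any number less than two of space derivatives of $u^{[m]}$, with integrability exponents that tend to $1$ as these orders are approached. Higher integrability of first order space derivatives was proved in \cite{GS19,BDKS19}. For sign-changing solutions in several dimensions we are not aware of any estimate for $\p_tu$ or $D^2\phi(u)$ in $L^p$ with $p>1$, even in the model case.

Our aim is to prove such estimates for all $m>1$, and to find the exact range of exponents when $m\geq(3+\sqrt5)/2\approx2.62$. Let
\begin{equation}\label{eq:pm}
p_m:=\begin{cases}
\dfrac{5m-3}{3m-2}, & 1<m\le2,\\[3mm]
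2-\Big(\dfrac{m-1}{m}\Big)^2, & 2\le m\le\frac{3+\sqrt5}{2},\\[3mm]
\dfrac{m}{m-1}, & m\ge\frac{3+\sqrt5}{2}.
\end{cases}
\end{equation}
Then $1+1/m<p_m\le m/(m-1)$ for every $m>1$.

\begin{theorem}\label{thm:local}
Let $\phi$ and $f$ be as above, let $1<p<p_m$, and let $J\subset I$ and $K\subset O$ be compact. Then every weak solution $u$ of \eqref{eq:main} with values in $J$ satisfies $\p_tu,D^2\phi(u)\in L^p_\loc(O)$ and
\begin{equation}\label{eq:local}
\|\p_tu\|_{L^p(K)}+\|D^2\phi(u)\|_{L^p(K)}\le C(d,p,\phi,f,J,K,O).
\end{equation}
On the other hand, for every such $\phi$ and $f=0$ there is a local weak solution with $\p_tu=\Delta\phi(u)\notin L^{m/(m-1)}_\loc$. In particular, the range of $p$ is optimal if $m\ge(3+\sqrt5)/2$.
\end{theorem}

No convexity or exact homogeneity of $\phi$ is needed. For the biofilm equation the theorem applies in every open set in which $|u|$ stays away from the singular value $1$, and it is optimal for $b\ge(1+\sqrt5)/2$. Our second result extends the B\'enilan--Crandall estimate, averaged in time, from $L^1$ to $L^p$.

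\begin{theorem}\label{thm:cauchy}
Let $m>1$, $1<p<p_m$ and $u_0\in L^1(\R^d)\cap L^p(\R^d)$. Let $u$ be the mild solution of $\p_tu=\Delta u^{[m]}$ in $(0,\infty)\times\R^d$ with $u(0)=u_0$. Then, for all $T>0$,
\begin{equation}\label{eq:cauchy}
\Big(\frac1T\int_T^{2T}\|\p_tu(t)\|_{L^p(\R^d)}^p+\|D^2u^{[m]}(t)\|_{L^p(\R^d)}^p\dd t\Big)^{1/p}\le\frac{C(d,m,p)}{T}\|u_0\|_{L^p(\R^d)}.
\end{equation}
Moreover, there is $u_0\in C_c(\R^d)$ for which $\p_tu\notin L_\loc^{m/(m-1)}((0,\infty)\times\R^d)$.
\end{theorem}

For $1<m<(3+\sqrt5)/2$ we do not know whether these estimates hold in the remaining range $p_m\le p<m/(m-1)$; see Remark \ref{rem:gap}.

The main idea is to use the \emph{loss} in the $L^1$-contraction between $u$ and its translates. This loss is a non-negative measure, and its mass is controlled by the $L^1$-modulus of continuity of $u$. If it vanishes for all small translations, then $u$ consists of planar travelling waves. Hence, in all but a controlled number of intrinsically scaled boxes, $u$ is close to such waves or to a stationary solution. In those boxes the degenerate set can be covered by smaller boxes whose total weight is at most half of the original one, and this can be iterated.

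Several tools are borrowed. Intrinsic scaling is due to DiBenedetto, see \cite{DB93}. Counting the places and scales at which a solution is far from a rigid model is the principle of quantitative stratification \cite{CN13}. The first step of the rigidity proof resembles the argument of \cite{SZ98} for stable elliptic solutions. Near flat sign changes we use the compactness method of \cite{Ca89}. For the free boundary of non-negative solutions, which is a different problem, regularity under flatness or cone conditions was proved in \cite{KKV18,LWZ26}.

The paper is organized as follows. Section \ref{sec:pre} contains notation, energy estimates and a compactness lemma. In Section \ref{sec:flat} we estimate the time derivative near flat sign changes. Section \ref{sec:rig} introduces the dissipation measures and contains the rigidity result. We prove \eqref{eq:local} in Section \ref{sec:reg}. In Section \ref{sec:cauchy} we prove \eqref{eq:cauchy} and the optimality statements.

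\section{Preliminaries}\label{sec:pre}

In this section we fix the setting and collect the basic estimates for weak solutions.

\subsection{Notation and weak solutions}

We write $z=(t,x)$, $P_r=(-r,r)\times B_r$ and $\rho^{[\alpha]}=|\rho|^\alpha\sign\rho$. The operators $\nabla$, $\Delta$ and $D^2$ act on $x$, and $\nabla_z$ is the space-time gradient. Affine functions $\ell$ always depend on $x$ only. The notation $X\lesssim Y$ stands for $X\le CY$, and $X\eqsim Y$ for $X\lesssim Y\lesssim X$. Constants may always depend on $d$, $m$ and $g$.

A \emph{weak solution} of \eqref{eq:main} is a measurable function $u$ with values in a compact subset of $I$ such that $\nabla\phi(u)\in L^2_\loc(O)$ and \eqref{eq:main} holds in the sense of distributions. We may change $g$ and $f$ outside a compact interval that contains $J$ and a neighbourhood of $0$, and we may divide $u$ by a constant. Hence we assume from now on that $I=\R$, that $f$ and $g$ are Lipschitz, that $g\eqsim1$, and that $J=[-1,1]$.

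For $h\in[0,1]$ let
\[
\phi_h(\rho):=\int_0^\rho|s|^{m-1}g(hs)\dd s,\qquad\beta_h:=\phi_h^{-1}.
\]
Then $\phi_1=\phi$ and, uniformly in $h$,
\begin{equation}\label{eq:beta}
\beta_h'(\rho)\eqsim|\rho|^{\frac1m-1},\qquad|\beta_h(\rho+s)-\beta_h(\rho)|\lesssim|\rho|^{\frac1m-1}|s|.
\end{equation}
The second bound follows from the first if $|s|\le|\rho|/2$, and from the $\frac1m$-H\"older continuity of $\beta_h$ otherwise.

\begin{definition}
An \emph{$(h,L)$-solution} is a bounded weak solution of $\p_tu=\Delta\phi_h(u)+F(u)$ for some $F$ with $F(0)=0$ and Lipschitz constant at most $L$. We always write $w=\phi_h(u)$.
\end{definition}

Let $u$ be an $(h,L)$-solution, $\lambda\in(0,1]$ and $r^2=\lambda^{m-1}\tau$. Then
\begin{equation}\label{eq:scaling}
\tilde u(t,x)=\lambda^{-1}u(t_0+\tau t,x_0+rx)
\end{equation}
is a $(\lambda h,\tau L)$-solution, and $\tilde w(t,x)=\lambda^{-m}w(t_0+\tau t,x_0+rx)$.

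\subsection{Energy estimates}

Estimates of the following type are well known, cf.\ \cite{Eb05,Ge21,Va07}. We include a proof for local solutions.

\begin{lemma}\label{lem:energy}
Let $u$ be an $(h,L)$-solution in $O$ with $|u|\le M$ and $L\leq M$. Let $K\subset O$ be compact and $0<\sigma<\min\{1,2/m\}$. Then, with constants depending on $M,K,O,\sigma$, and for all small $(\tau,\xi)$,
\begin{gather}
\int_K|\nabla_zw|^2+|\p_tu^{[\frac{m+1}2]}|^2\lesssim1,\label{eq:energy}\\
\int_K|u(t+\tau,x+\xi)-u(t,x)|\lesssim|\tau|^{\frac2{m+1}}+|\xi|^\sigma.\label{eq:modulus}
\end{gather}
Moreover, let $S$ be Lipschitz and piecewise $C^1$, let $k=k(x)$ be locally in $H^1\cap L^\infty$, and let $\eta\in C_c^\infty(O)$. Then
\begin{equation}\label{eq:chain}
\int\nabla w\cdot\nabla\big(S(w-k)\eta\big)=\int B\,\p_t\eta+F(u)S(w-k)\eta,\quad B:=\int_k^wS(\rho-k)\beta_h'(\rho)\dd\rho.
\end{equation}
\end{lemma}

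\begin{proof}
For $\tau>0$ put $\delta v=v(\cdot+\tau,\cdot)-v$ and $v^\tau=\tau^{-1}\int_0^\tau v(\cdot+s,\cdot)\dd s$. Then $\delta u/\tau=\Delta w^\tau+F(u)^\tau$ and $\p_tw^\tau=\delta w/\tau$. Testing with $\eta^2\delta w/\tau$ gives
\[
X:=\int\eta^2\frac{\delta u\,\delta w}{\tau^2}=\int\eta\,\p_t\eta\,|\nabla w^\tau|^2+\int\big(\eta F(u)^\tau-2\nabla\eta\cdot\nabla w^\tau\big)\eta\frac{\delta w}\tau.
\]
We have
\begin{equation}\label{eq:alg}
|\delta w|^2+|\delta u|^{m+1}\lesssim|\delta(u^{[\frac{m+1}2]})|^2\lesssim\delta u\,\delta w.
\end{equation}
Young's inequality therefore yields $X\lesssim1+\|\nabla w\|_{L^2(K')}^2$, where $K'$ is a compact neighbourhood of $\supp\eta$. In particular, $w\in H^1_\loc(O)$, so that $S(w-k)\eta$ is an admissible test function. Since $u\,\p_tS(w-k)=\p_t(uS(w-k)-B)$, we obtain \eqref{eq:chain}.

Take $k=0$ in \eqref{eq:chain} and write $\int S(w)\nabla w\cdot\nabla\eta=-\int(\int_0^wS)\Delta\eta$. This bounds $\int S'(w)|\nabla w|^2\eta$ in terms of the supremum of $|S|$ on $\phi_h([-M,M])$. The choice $S(\rho)=\rho$ bounds $\nabla w$ in $L^2_\loc$, and hence $X\lesssim1$. By \eqref{eq:alg}, this proves \eqref{eq:energy} and the case $\xi=0$ of \eqref{eq:modulus}.

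Finally, let $\eps\in(0,1)$, choose $S(\rho)=((|\rho|+\gamma)^\eps-\gamma^\eps)\sign\rho$ and let $\gamma\to0$. We find that the gradient $\nabla v$ of $v=w^{[(1+\eps)/2]}$ is bounded in $L^2_\loc$. Since $u$ is a H\"older function of $v$ with exponent $\min\{1,\frac2{m(1+\eps)}\}$, the case $\tau=0$ of \eqref{eq:modulus} follows.
\end{proof}

As $\p_tu$ is not yet known to be a function, we define
\[
\dot u:=\p_tw/\phi_h'(u)\ \text{ on }\{u\ne0\},\qquad\dot u:=0\ \text{ on }\{u=0\}.
\]
For $\gamma>0$, the function $(|u|-\gamma)_+\sign u$ is a Lipschitz function of $w$, and its time derivative is $\dot u\one_{\{|u|>\gamma\}}$. Letting $\gamma\to0$ we see that
\begin{equation}\label{eq:dot}
\dot u\in L^1_\loc(O)\quad\Longrightarrow\quad\p_tu=\dot u.
\end{equation}

\subsection{Interior estimates and compactness}

Away from $u=0$ the classical theory applies.

\begin{lemma}\label{lem:interior}
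Let $u$ be an $(h,L)$-solution in an open cylinder $P$, where $L\le1$, and let $0<c\le|w|\le1/c$. Then $w\in C^1(P)$, and for every compact $K\subset P$ and every affine $\ell$,
\[
\|w-\ell\|_{C^1(K)}\le C(c,K,P)\big(\|w-\ell\|_{L^2(P)}+L\big).
\]
If $L=0$, then $u\in C^\infty(P)$.
\end{lemma}

\begin{proof}
The equation for $u$ is uniformly parabolic, so $u$ satisfies interior H\"older estimates by the De Giorgi--Nash theorem. The function $v=w-\ell$ solves $\p_tv=\phi_h'(u)(\Delta v+F(u))$. The coefficient is H\"older continuous, and the local H\"older norm of $F(u)$ is $\lesssim L$. The claim follows from the interior $L^q$ and Schauder estimates \cite[Chapters III and IV]{LSU68}.
\end{proof}

We also use the classical theorem that every $(h,0)$-solution, of arbitrary sign, has a continuous representative \cite{DB83,Sa83}; see \cite{Li20} for H\"older continuity.

\begin{lemma}\label{lem:compact}
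Let $u_n$ be $(h_n,L_n)$-solutions in $O$ with $|u_n|\le M$ and $L_n\to0$. Along a subsequence, $h_n\to h$ and $u_n\to u$ in $L^\infty_\loc(O)$, where $u$ is a continuous $(h,0)$-solution.
\end{lemma}

\begin{proof}
By \eqref{eq:energy} we may assume that $h_n\to h$ and that $w_n\to w$ almost everywhere and weakly in $H^1_\loc$. Then $u=\beta_h(w)$ is an $(h,0)$-solution, and hence continuous.

Let $P\Subset O$ be a cylinder, $\gamma\in(0,1)$ and $k_j=\sup_Pw+(2-2^{-j})\gamma$. Apply \eqref{eq:chain} to $u_n$ with $S(\rho)=\rho_+$ and $k=k_j$. Since $(w_n-k_j)_+^2\lesssim B\lesssim\one_{\{w_n>k_j\}}$, we obtain
\[
\operatorname*{ess\,sup}_t\int\eta^2(w_n-k_j)_+^2\dd x+\int\big|\nabla\big(\eta(w_n-k_j)_+\big)\big|^2\lesssim\|\eta\|_{C^1}^2\,|\{w_n>k_j\}\cap\supp\eta|.
\]
Let the cylinders $P^j$ shrink dyadically from $P$ to the concentric cylinder $P'$ of half the size, and put $a_j=|\{w_n>k_j\}\cap P^j|$. The parabolic Sobolev inequality gives
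\[
a_{j+1}\le C(P,\gamma)\,16^ja_j^{1+2/(d+2)}.
\]
As $a_0\to0$ for $n\to\infty$, it follows that $w_n\le\sup_Pw+2\gamma$ in $P'$ for large $n$. The lower bound is analogous. Now cover a given compact set by finitely many $P'$ for which the oscillation of $w$ on $P$ is at most $\gamma$.
\end{proof}

\section{Flat interfaces}\label{sec:flat}

In this section we estimate $\dot u$ near a sign change at which $w$ is close to a linear function. The main result is the following.

\begin{proposition}\label{prop:flat}
Let $0<\alpha<1/m$. There are $\eps_0,C>0$ with the following property. If $u$ is an $(h,\eps_0)$-solution in $P_1$ and $|w-\nu\cdot x|\le\eps_0$ for a unit vector $\nu$, then
\[
|\dot u|\le C|w|^{\alpha-1}\ \text{ a.e.\ in }P_{1/2}\cap\{w\ne0\},\qquad|P_{1/2}\cap\{0<|w|<\delta\}|\le C\delta\ \text{ for }\delta>0.
\]
\end{proposition}

We call a zero $z_0$ of a continuous solution \emph{non-degenerate} if $w$ is $C^1$ in $(t,x)$ near $z_0$ and $\nabla w(z_0)\ne0$. All other zeros are \emph{degenerate}. They form a relatively closed set.

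\begin{corollary}\label{cor:flat}
Let $1<p<m/(m-1)$ and let $u_n\to u$ be as in Lemma \ref{lem:compact}. Assume that $z_0\in O$ is not a degenerate zero of $u$. Then there are a neighbourhood $N$ of $z_0$ and $C>0$ such that, for all large $n$ and all $\delta>0$,
\[
\int_N|\dot u_n|^p\le C,\qquad|N\cap\{0<|w_n|<\delta\}|\le C\delta.
\]
\end{corollary}

\begin{proof}
If $u(z_0)\ne0$, use Lemma \ref{lem:interior}. Otherwise choose $\alpha<1/m$ with $(1-\alpha)p<1$, and rescale by \eqref{eq:scaling} with $\lambda^m=r|\nabla w(z_0)|$. Then $\tau/r\eqsim r^{1/m}$, so $\tilde w\to\nu\cdot x$ uniformly in $P_1$ as $r\to0$, where $\nu=\nabla w(z_0)/|\nabla w(z_0)|$. For a fixed small $r$, Proposition \ref{prop:flat} thus applies to $\tilde u_n$ for all large $n$. Its two bounds imply the claim, since $(1-\alpha)p<1$.
\end{proof}

The proof of Proposition \ref{prop:flat} rests on two lemmas. In both, $\ell$ is an affine function with
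\begin{equation}\label{eq:ell}
|\ell(0)|\le1,\qquad\tfrac12\le|\nabla\ell|\le2,
\end{equation}
so that $|\ell|<3$ in $B_1$. For $\eta\in C_c^\infty(P_1)$ with $0\le\eta\le1$, and for $\delta>0$, we have
\begin{equation}\label{eq:trace}
\int_{\{|\ell|<\delta\}}|\ell|^{\frac1m-1}\eta^3v^2\le C(\eta)\,\delta^{\frac1m}\int_{\supp\eta}\big(\eta^3|v||\nabla v|+v^2\big).
\end{equation}
Indeed, on each line parallel to $\nabla\ell$ the supremum of $\eta^3v^2$ is at most its variation, and the integral of $|\ell|^{1/m-1}$ over $\{|\ell|<\delta\}$ is $\lesssim\delta^{1/m}$.

\subsection{The linearized equation}

\begin{lemma}\label{lem:linear}
Let $\ell$ satisfy \eqref{eq:ell} and let $\omega=\beta_h'(\ell)$. Assume that $\|v\|_{L^2(P_{3/4})}\le1$, $\nabla v\in L^2(P_{3/4})$ and $\p_t(\omega v)=\Delta v$ in $P_{3/4}$. Then there is an affine function $\ell_1$ with
\[
|\ell_1(0)|+|\nabla\ell_1|\le C_1,\qquad|v(t,x)-\ell_1(x)|\le C_1\big(|t|+|x|^{1+\frac1m}\big)\quad\text{in }P_{1/2},
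\]
where $C_1$ depends only on $d$, $m$ and $g$.
\end{lemma}

\begin{proof}
After a rotation, $\omega$ depends only on $x_1$. Write $x=(x_1,x')$. By mollifying in $(t,x')$, we may assume that every derivative $V$ of $v$ with respect to $(t,x')$, of any order, satisfies $V,\nabla V\in L^2_\loc$. Each $V$ solves the same equation, and \eqref{eq:trace} justifies the following tests.

Testing with $\eta^4V$ gives
\[
\int\eta^4|\nabla V|^2\lesssim\int\eta^3\big(|V||\nabla V|+\omega V^2\big).
\]
By \eqref{eq:beta}, \eqref{eq:trace} and Young's inequality, it follows that $\int\eta^4|\nabla V|^2\lesssim\int_{\supp\eta}V^2$. Testing with $\eta^2\p_tV$ and using $\omega\gtrsim1$ gives $\int\eta^2|\p_tV|^2\lesssim\int_{\supp\eta}|\nabla V|^2$.

By induction, each $V$ and $\p_1V$ is bounded in $L^2(P_{2/3})$, uniformly in the mollification. Sobolev's embedding in $(t,x')$ and in $x_1$ shows that each $V$ is bounded in $P_{5/8}$. Hence $|\p_1^2V|=|\omega\p_tV-\Delta_{x'}V|\lesssim|\ell|^{1/m-1}$ there. Integrating in $x_1$, we find that $\p_1V$ is bounded and $\frac1m$-H\"older continuous in $x_1$ on $P_{1/2}$. Thus $\p_tv$ is bounded and $\nabla v$ is $\frac1m$-H\"older continuous in $x$. We take $\ell_1(x)=v(0,0)+\nabla v(0,0)\cdot x$.
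\end{proof}

\subsection{Improvement of flatness}

We say that $u$ is \emph{$(\ell,\eps)$-flat} if $u$ is an $(h,\eps^2)$-solution in $P_1$ for some $h$, the function $\ell$ satisfies \eqref{eq:ell}, $|w|\le4$, and $\|w-\ell\|_{L^2(P_1)}\le\eps$.

\begin{lemma}\label{lem:improve}
Let $0<\alpha<1/m$. There are $\theta\in(0,\frac14)$ and $\eps_1,C>0$ such that the following holds whenever $u$ is $(\ell,\eps)$-flat with $0<\eps\le\eps_1$ and $\frac34\le|\nabla\ell|\le\frac54$.
\begin{enumerate}[(i)]
\item If $|\ell(0)|>\theta/2$, then $w$ is $C^1$ near $0$, $|w(0)|\ge\theta/8$, and $|\p_tw(0)|+|\nabla w(0)-\nabla\ell|\le C\eps$.
\item If $|\ell(0)|\le\theta/2$, then the rescaled solution with $\tilde w(t,x)=\theta^{-1}w(\theta^{1+1/m}t,\theta x)$ is $(\tilde\ell,\theta^\alpha\eps)$-flat for some $\tilde\ell$ with $|\nabla\tilde\ell-\nabla\ell|\le C\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
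Fix $\theta\in(0,\frac14)$ such that $2C_1|P_1|^{1/2}\theta^{1/m}\le\theta^\alpha/2$. By Lemma \ref{lem:compact}, $\|w-\ell\|_{L^\infty(P_{3/4})}$ tends to zero with $\eps$, uniformly over all $(\ell,\eps)$-flat solutions. We may therefore assume that it is at most $\theta/8$. In case (i) we then have $|w|\ge\theta/8$ in $P_{\theta/8}$, and Lemma \ref{lem:interior} applies.

Suppose that (ii) fails with $C=C_1$ for $(\ell_n,\eps_n)$-flat solutions $u_n$, where $\eps_n\to0$. We may assume that $h_n\to h$ and $\ell_n\to\ell$. Put
\[
v_n=\frac{w_n-\ell_n}{\eps_n},\qquad y_n=\frac{u_n-\beta_{h_n}(\ell_n)}{\eps_n}.
\]
Then $\p_ty_n=\Delta v_n+O(\eps_n)$, and $|y_n|\lesssim|\ell_n|^{1/m-1}|v_n|$ by \eqref{eq:beta}. We use \eqref{eq:chain} with $S(\rho)=\rho$, $k=\ell_n$ and the cut-off $\eta^4$, where $\eta=1$ on $P_{3/4}$. Since $0\le B\le\eps_n^2y_nv_n$ and $\Delta\ell_n=0$, this gives
\[
\int\eta^4|\nabla v_n|^2\lesssim1+\int\eta^3\big(|v_n||\nabla v_n|+|\ell_n|^{\frac1m-1}v_n^2\big).
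\]
By \eqref{eq:trace} and Young's inequality the left-hand side is bounded. Using \eqref{eq:trace} again,
\begin{equation}\label{eq:strip}
\int_{P_{3/4}\cap\{|\ell_n|<\delta\}}v_n^2+|y_n|\lesssim\delta^{\frac1m}.
\end{equation}
On compact subsets of $P_{3/4}\setminus\{\ell=0\}$, Lemma \ref{lem:interior} bounds $v_n$ in $C^1$ for large $n$. Along a subsequence, $v_n\to v$ and $y_n\to\beta_h'(\ell)v$ uniformly on these sets. By \eqref{eq:strip}, these limits also hold in $L^2(P_{3/4})$ and $L^1(P_{3/4})$, respectively. Hence Lemma \ref{lem:linear} applies to $v$.

Let $\tilde\ell_n(x)=\theta^{-1}(\ell_n+\eps_n\ell_1)(\theta x)$. Then
\[
\limsup_{n\to\infty}\eps_n^{-1}\|\tilde w_n-\tilde\ell_n\|_{L^2(P_1)}\le2C_1|P_1|^{1/2}\theta^{1/m}\le\theta^\alpha/2.
\]
For large $n$, the function $\tilde\ell_n$ satisfies \eqref{eq:ell}, and $|\tilde w_n|\le\frac12+\frac54+\frac18\le4$. The rescaled reaction term has Lipschitz constant at most $\theta^{1+1/m}\eps_n^2\le(\theta^\alpha\eps_n)^2$. So (ii) holds for large $n$, which is a contradiction.
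\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Let $z_0\in P_{1/2}$, $r_k=\theta^k/2$ and
\[
w_k(t,x)=r_k^{-1}w(t_0+r_k^{1+1/m}t,x_0+r_kx).
\]
Fix $\eps\le\eps_1$ with $C\eps/(1-\theta^\alpha)\le\frac14$, where $C$ is the constant of Lemma \ref{lem:improve}. If $\eps_0$ is small, the solution corresponding to $w_0$ is $(\ell_0,\eps)$-flat with $\ell_0(x)=\nu\cdot(2x_0+x)$. We apply Lemma \ref{lem:improve}(ii) as long as possible. At step $k$ the solution is $(\ell_k,\theta^{k\alpha}\eps)$-flat, and $|\nabla\ell_k-\nu|\le\frac14$.

If the iteration never stops, then $|w_k|\le4$ for all $k$, so $w$ has essential limit $0$ at $z_0$. For almost every $z_0$ with $w(z_0)\ne0$ we therefore reach case (i) at some step $k$. Scaling back gives
\[
|w(z_0)|\eqsim r_k,\qquad|\p_tw(z_0)|\lesssim r_k^{\alpha-\frac1m},\qquad\nu\cdot\nabla w(z_0)\ge\tfrac12.
\]
The first assertion follows from $|\dot u|\eqsim|w|^{1/m-1}|\p_tw|$. On almost every segment in $P_{1/2}$ parallel to $\nu$, the function $w$ is absolutely continuous. Its derivative is at least $\frac12$ almost everywhere on $\{w\ne0\}$, and it vanishes almost everywhere on $\{w=0\}$. Such a segment meets $\{0<|w|<\delta\}$ in a set of length at most $4\delta$, which proves the second assertion.
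\end{proof}

\section{Dissipation and rigidity}\label{sec:rig}

In this section we compare a solution with its translates. For an $(h,L)$-solution $u$ in $O$ and $y\in\R^{1+d}$ we define the distribution
\begin{equation}\label{eq:mu}
\mu_y:=\Delta|w(\cdot+y)-w|-(\p_t-L)|u(\cdot+y)-u|\qquad\text{in }O\cap(O-y).
\end{equation}
The next lemma is Kato's inequality. The proof, by doubling the time variable, follows Otto \cite{Ot96}.

\begin{lemma}\label{lem:kato}
The distribution $\mu_y$ is a non-negative measure.
\end{lemma}

\begin{proof}
Let $\tilde u=u(\cdot+y)$, $S(\rho)=\max\{-1,\min\{\rho/\gamma,1\}\}$, and let $\eta=\eta(t,s,x)\ge0$ be a test function. We use \eqref{eq:chain} for $u(t,x)$ with $k=\tilde w(s,\cdot)$, and for $\tilde u(s,x)$ with $k=w(t,\cdot)$. We integrate over the remaining time variable, add the two identities, and drop the non-negative term $S'(w-\tilde w)|\nabla w-\nabla\tilde w|^2\eta$. As $\gamma\to0$, both functions $B$ converge boundedly to $|u-\tilde u|$. Thus
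\[
\int|w(t,x)-\tilde w(s,x)|\Delta\eta+|u(t,x)-\tilde u(s,x)|(\p_t\eta+\p_s\eta+L\eta)\dd t\dd s\dd x\ge0.
\]
Now take $\eta=\eta_0(\frac{t+s}2,x)\psi(t-s)$ and let $\psi$ run through a sequence of mollifiers.
\end{proof}

The case of equality is rigid.

\begin{proposition}\label{prop:rigid}
Let $\Omega\Subset O$ be open and convex. Let $u$ be a continuous $(h,0)$-solution in $O$ such that $\mu_y=0$ in $\Omega$ for all small $y$. Then every degenerate zero $z_0\in\Omega$ has a neighbourhood in which either $u\equiv0$, or
\[
\p\{u\ne0\}\subset\Pi\quad\text{and}\quad|u|^{m-1}\le C\dist(\cdot,\Pi)
\]
for a hyperplane $\Pi\subset\R^{1+d}$ and a constant $C$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:interior}, $u$ is smooth in $\Omega'=\Omega\cap\{u\ne0\}$. Let $G=\Omega'\cap\{\nabla_zw\ne0\}$.

\emph{Step 1:} The direction $n=\nabla_zw/|\nabla_zw|$ is locally constant in $G$.

Let $y\in\R^{1+d}$. Dividing $\mu_{\eps y}=0$ by $\eps$ and letting $\eps\downarrow0$, we obtain
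\[
\p_t|\p_yu|=\Delta\big(\phi_h'(u)|\p_yu|\big)\qquad\text{in }\Omega',
\]
where $\p_y=y\cdot\nabla_z$. This is a linear parabolic equation with a smooth positive coefficient. Hence $|\p_yu|$ is smooth, and so is $|\p_yw|$. At a zero of $\p_yw$ the smooth function $|\p_yw|$ has a minimum, which forces $\nabla_z\p_yw=0$ there. At each point of $G$, the symmetric matrix $\nabla_z^2w$ therefore annihilates all $y\perp n$. It is thus a multiple of $n\otimes n$, and this means that $\nabla_zn=0$.

\emph{Step 2:} If $u$ has a zero in $\Omega$, then every component of $\Omega'$ is the intersection of $\Omega$ with an open half-space, and $u$ is a travelling wave on it.

A component that does not meet $G$ carries a non-zero constant, and by continuity it is all of $\Omega$. So every component contains a point $z_1\in G$. The spatial part of $n(z_1)$ is not zero, since otherwise $\p_tu=\Delta w=0$ near $z_1$, and then $\nabla_zw(z_1)=0$. Hence $u=U(s)$ near $z_1$, where $s=\nu\cdot x-ct$, $|\nu|=1$ and $U'>0$. Integrating the equation once gives
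\begin{equation}\label{eq:ode}
\phi_h'(U)U'=A-cU
\end{equation}
for a constant $A$. Continue $U$ to the maximal solution of \eqref{eq:ode} with values in $\R\setminus\{0\}$, defined on an interval $\Lambda$. By uniqueness for ordinary differential equations, $U'>0$ on $\Lambda$. Since $|U'|\lesssim|U|$ for $|U|\ge1$, there is no blow-up. So $\Lambda$ is either $\R$ or a half-line at whose endpoint $U$ tends to $0$.

Let $H=\Omega\cap\{s\in\Lambda\}$, which is convex. The set of points of $H$ near which $u=U(s)$ is open and non-empty. At a limit point $z\in H$ of this set we have $u=U(s)\ne0$ and $\nabla_zu=\nabla_z(U(s))\ne0$. Thus $z\in G$, and near $z$ the solution is again a travelling wave. It coincides with $U(s)$ on an open subset, and hence near $z$ by uniqueness for \eqref{eq:ode}. Consequently $u=U(s)$ in all of $H$. As $u$ has a zero, $\Lambda$ is a half-line. Moreover $u=0$ on $\Omega\cap\p H$, so $H$ is the component of $z_1$.

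\emph{Step 3:} Conclusion.

Consider a ball of radius $2r$ around $z_0$ that is contained in $\Omega$. A component that meets the concentric ball of radius $r$ contains a half-ball of radius $r$. Since components are disjoint, there are only finitely many of these. In a small neighbourhood of $z_0$ we therefore see only components that have $z_0$ on their boundary. There are at most two of them, and if there are two, they lie on opposite sides of the same hyperplane.

If there is none, then $u\equiv0$ near $z_0$. Otherwise $u$ is a function of a single variable $s=\nu\cdot x-ct$ near $z_0$, and $\p\{u\neq0\}$ is locally the hyperplane $\Pi=\{s=s(z_0)\}$. The equation holds across $\Pi$, so $w'+cu=A$ with the same constant $A$ on both sides. In particular $w$ is $C^1$. As $z_0$ is degenerate, $A=0$. Hence $|(|u|^{m-1})'|\lesssim|c|$ where $u\ne0$, which gives the claimed bound.
\end{proof}

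\section{Regularity}\label{sec:reg}

In this section we prove \eqref{eq:local}. We first treat boxes in which the energy or the dissipation is small, and then count the remaining boxes. Throughout, $1<p<m/(m-1)$ is fixed.

\subsection{Intrinsic boxes}

A \emph{box} of size $(\tau,r)$ is a set
\[
Q=(j\tau,kr)+[0,\tau]\times[0,r]^d,\qquad j\in\Z,\quad k\in\Z^d,\quad\tau,r\in\{2^{-i}:i\in\N_0\},\quad r^2\le\tau.
\]
We define its \emph{height} and its \emph{weight} by
\[
h(Q):=(r^2/\tau)^{\frac1{m-1}}\le1,\qquad W(Q):=\big(h(Q)/\tau\big)^p|Q|.
\]
Let $Q^*$ be the concentric open rectangle whose sides are five times as long. We call $Q$ \emph{admissible} for $u$ if $|u|\le h(Q)$ in $Q^*$. The unit box $Q_0=[0,1]^{1+d}$ has height and weight $1$.

Let $\Omega_0=(-\frac12,\frac32)^{1+d}$, and fix $\chi\in C_c^\infty((-1,2)^{1+d})$ with $0\le\chi\le1$ and $\chi=1$ on $\Omega_0$. For an $(h,L)$-solution $u$ in $Q_0^*=(-2,3)^{1+d}$ we put
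\[
\mathcal E(u):=\int_{Q_0^*}|\p_tu^{[\frac{m+1}2]}|^2,\qquad\mathcal D(u):=\int_{(-1,1)^{1+d}}\langle\mu_y,\chi\rangle\dd y.
\]

\begin{proposition}\label{prop:step}
There are $\eps_*,C_*>0$ with the following property. Let $u$ be an $(h,L)$-solution in $Q_0^*$ with $|u|\le1$, $L\le\eps_*$ and $\min\{\mathcal E(u),\mathcal D(u)\}\le\eps_*$. Then there is a finite, possibly empty, family $\mathcal C$ of admissible boxes contained in $Q_0$ such that
\[
\sum_{Q\in\mathcal C}W(Q)\le\frac12,\qquad\int_{Q_0\setminus\bigcup\mathcal C}|\dot u|^p\le C_*.
\]
\end{proposition}

We first construct the family in the limiting case.

\begin{lemma}\label{lem:cover}
Let $u$ be a continuous $(h,0)$-solution in $Q_0^*$ with $\mathcal E(u)=0$ or $\mathcal D(u)=0$. Let $\Sigma$ be the set of its degenerate zeros in $Q_0$. Then there is a finite family $\mathcal C$ of boxes in $Q_0$, of total weight at most $\frac12$, whose union is a neighbourhood of $\Sigma$ relative to $Q_0$. Moreover, $Q^*\Subset Q_0^*$ and $\sup_{Q^*}|u|<h(Q)$ for all $Q\in\mathcal C$.
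\end{lemma}

\begin{proof}
The boxes in $Q_0$ of a given size that meet a compact set $E\subset Q_0$ form a relative neighbourhood of $E$. We describe three situations in which the size can be chosen such that these boxes have the two required properties and arbitrarily small total weight. Constants may depend on $u$.

(a) \emph{$E$ lies in the interior of $\{u=0\}$.} Fix $\tau$ so small that $u=0$ on $Q^*$ whenever $r\le\tau$. The total weight is at most $(h(Q)/\tau)^p$, which tends to $0$ as $r\to0$.

(b) \emph{$E$ lies in finitely many hyperplanes, and $|u|^{m-1}\lesssim\dist(\cdot,E)$ near $E$.} Take $\tau=2^{-i}r$. Then $\sup_{Q^*}|u|^{m-1}\le Cr<2^ir=h(Q)^{m-1}$ for a fixed large $i$ and all small $r$. The boxes have total volume $\lesssim r$. Their total weight is therefore
\[
\lesssim r^{1+\frac p{m-1}-p}.
\]
This tends to $0$ as $r\to0$, because $p<m/(m-1)$ implies $p(m-2)<m-1$.

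(c) \emph{$w$ is a smooth function of $x$ alone, $|E|=0$, and $w=|\nabla w|=0$ on $E$.} Then $\sup_{Q^*}|u|^m\le Cr^2$. Choose the dyadic number $\tau$ such that $Cr^2<h(Q)^m\le2^{m/(m-1)}Cr^2$. Then $\tau\eqsim r^{2/m}$, which is an allowed size for small $r$, and $h(Q)/\tau=h(Q)^m/r^2\lesssim1$. The total weight is bounded by a multiple of the total volume, and this tends to $|E|=0$ as $r\to0$.

If $\mathcal E(u)=0$, then $w$ is independent of $t$ and harmonic. We take $E=\Sigma$, and use (a) if $w\equiv0$ and (c) otherwise.

If $\mathcal D(u)=0$, then the continuous non-negative function $y\mapsto\langle\mu_y,\chi\rangle$ vanishes. So Proposition \ref{prop:rigid} applies in $\Omega_0$, and by compactness $E=\Sigma\cap\p\{u\ne0\}$ satisfies (b). The part of $\Sigma$ that is not covered by the resulting boxes has its closure in the interior of $\{u=0\}$. We cover this closure by (a).
\end{proof}

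\begin{proof}[Proof of Proposition \ref{prop:step}]
Suppose that the claim fails for $\eps_*=1/n$, $C_*=n$ and a solution $u_n$. By Lemma \ref{lem:compact} we may assume that $u_n\to u$ locally uniformly in $Q_0^*$. Under this convergence $\mathcal E$ is lower semicontinuous, and $\mathcal D$ is continuous by \eqref{eq:mu}. Hence Lemma \ref{lem:cover} applies to $u$. The boxes of the resulting family $\mathcal C$ are admissible for $u_n$ if $n$ is large.

The closure of $Q_0\setminus\bigcup\mathcal C$ contains no degenerate zero of $u$. It is therefore covered by finitely many of the neighbourhoods in Corollary \ref{cor:flat}, and the integral of $|\dot u_n|^p$ over it stays bounded. This is a contradiction.
\end{proof}

\subsection{A packing estimate}

Let $u$ and $K$ be as in Theorem \ref{thm:local}. After the reduction in Section \ref{sec:pre}, $u$ is a $(1,L)$-solution with $|u|\le1$. Choose a dyadic number $r_0$ that is small compared with $\dist(K,\p O)$ and satisfies $Lr_0^2\le\eps_*$. Let $\mathcal A_0$ be the family of boxes of size $(r_0^2,r_0)$ that meet $K$. They have height $1$ and are thus admissible.

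Let $\mathcal Q$ be the family of all admissible boxes that are contained in a box of $\mathcal A_0$. For $Q\in\mathcal Q$ of size $(\tau,r)$, let $u_Q$ be the rescaling \eqref{eq:scaling} with $\lambda=h(Q)$ that takes $Q$ to $Q_0$. It is an $(h(Q),\tau L)$-solution in $Q_0^*$ with $|u_Q|\le1$ and $\tau L\le\eps_*$. We call $Q$ \emph{bad} if $\mathcal E(u_Q)>\eps_*$ and $\mathcal D(u_Q)>\eps_*$, and \emph{good} otherwise. In the rest of this section, constants depend only on $d,p,\phi,f,J,K,O$.

\begin{lemma}\label{lem:packing}
If $1<p<p_m$, then $\sum_{Q\text{ bad}}W(Q)\lesssim1$.
\end{lemma}

\begin{proof}
Let $V(h,\tau)$ be the total volume of the bad boxes of height $h$ and duration $\tau$. Their width is $r=h^{(m-1)/2}\tau^{1/2}$, and their enlargements $Q^*$ have bounded overlap.

\emph{Step 1:} Two bounds for $V$. Scaling back, the inequality $\mathcal E(u_Q)>\eps_*$ reads
\[
\eps_*h^{m+1}\tau^{-2}|Q|<\int_{Q^*}|\p_tu^{[\frac{m+1}2]}|^2.
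\]
Summing over $Q$ and using \eqref{eq:energy} gives
\begin{equation}\label{eq:V1}
V(h,\tau)\lesssim\tau^2h^{-m-1}.
\end{equation}
Let $\chi_Q$ be the cut-off $\chi$ transported to $Q$. The inequality $\mathcal D(u_Q)>\eps_*$ reads
\[
\eps_*\frac h\tau|Q|<\int_{(-1,1)^{1+d}}\langle\mu_{(\tau s,r\xi)},\chi_Q\rangle\dd s\dd\xi,
\]
where the measures now belong to $u$. We have $\sum_Q\chi_Q\lesssim\eta$ for one fixed $\eta\in C_c^\infty(O)$. Moreover, by \eqref{eq:mu},
\[
\langle\mu_y,\eta\rangle\lesssim\|u(\cdot+y)-u\|_{L^1(\supp\eta)}.
\]
Since $\mu_y\ge0$, we can sum over $Q$ and use \eqref{eq:modulus}. For every $0<\sigma<\min\{1,2/m\}$ we obtain
\begin{equation}\label{eq:V2}
V(h,\tau)\lesssim\frac\tau h\big(\tau^{\frac2{m+1}}+r^\sigma\big)=\tau^{1+\frac2{m+1}}h^{-1}+\tau^{1+\frac\sigma2}h^{\frac{(m-1)\sigma}2-1}.
\end{equation}

\emph{Step 2:} Summation. Both $\tau$ and $h^{m-1}$ belong to $\{2^{-i}:i\in\N_0\}$. By \eqref{eq:V1} and \eqref{eq:V2} it suffices to show that
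\begin{equation}\label{eq:series}
\sum_{h,\tau}\Big(\frac h\tau\Big)^p\min\big\{\tau^{1+\kappa}h^{-\gamma},\tau^2h^{-m-1}\big\}<\infty
\end{equation}
for the pairs $(\kappa,\gamma)=(\frac2{m+1},1)$ and $(\kappa,\gamma)=(\frac\sigma2,1-\frac{(m-1)\sigma}2)$. For both, $0<\kappa<1$ and $0<\gamma\le1$. We bound the minimum by the geometric mean with weights $1-\vartheta$ and $\vartheta$. This gives a product of two convergent geometric series if
\[
\gamma+\vartheta(m+1-\gamma)<p<1+\kappa+\vartheta(1-\kappa).
\]
Choose $\vartheta$ slightly below $(p-\gamma)/(m+1-\gamma)$, which lies in $(0,1)$ because $1<p<2$. Then both inequalities hold, provided that
\[
p<q(\kappa,\gamma):=\frac{(1+\kappa)(m+1)-2\gamma}{m+\kappa-\gamma}.
\]
For the second pair, as $\sigma\uparrow\min\{1,2/m\}$, the number $q$ tends to
\[
q_m:=2-\frac{m-1}{3m-2}\quad\text{if }m\le2,\qquad q_m:=2-\frac{(m-1)^2}{m^2}\quad\text{if }m\ge2.
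\]
For the first pair, $q=2-\frac{(m-1)^2}{m^2+1}$. This is at least $q_m$, where for $m\le2$ we use that $(m-1)(3m-2)\le m^2+1$. Hence \eqref{eq:series} holds for $p<q_m$ and a suitable $\sigma$. Finally, $m/(m-1)\le q_m$ if and only if $m^2-3m+1\ge0$. Therefore $p_m=\min\{q_m,m/(m-1)\}$, and the lemma follows.
\end{proof}

\begin{remark}\label{rem:gap}
Lemma \ref{lem:packing} is the only place where we need $p<p_m$ rather than $p<m/(m-1)$. A better count of the bad boxes would directly enlarge the range in both theorems for $m<(3+\sqrt5)/2$.
\end{remark}

\subsection{Proof of the local estimate}

\begin{proof}[Proof of \eqref{eq:local}]
We assign to each $Q\in\mathcal Q$ a finite family $\mathcal C(Q)\subset\mathcal Q$ of proper sub-boxes.

If $Q$ is good, we apply Proposition \ref{prop:step} to $u_Q$ and map the resulting boxes back into $Q$. This map multiplies heights by $h(Q)$ and weights by $W(Q)$, and it preserves admissibility. Thus
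\begin{equation}\label{eq:good}
\sum_{Q'\in\mathcal C(Q)}W(Q')\le\tfrac12W(Q),\qquad\int_{Q\setminus\bigcup\mathcal C(Q)}|\dot u|^p\le C_*W(Q).
\end{equation}
If $Q$ is bad and has size $(\tau,r)$, we let $\mathcal C(Q)$ be its subdivision into boxes of size $(\tau/4,r/2)$. These have the same height as $Q$, so they are admissible. Their total weight is $4^pW(Q)$.

Define $\mathcal A_{n+1}=\mathcal A_0\cup\bigcup_{Q\in\mathcal A_n}\mathcal C(Q)$ and $\mathcal A=\bigcup_n\mathcal A_n$. The $\mathcal A_n$ are increasing finite sets, in which no box is counted twice. By Lemma \ref{lem:packing}, the sums $S_n=\sum_{Q\in\mathcal A_n}W(Q)$ satisfy
\[
S_{n+1}\le S_0+\tfrac12S_n+4^p\sum_{Q\text{ bad}}W(Q)\le\tfrac12S_n+C.
\]
Hence $\sum_{Q\in\mathcal A}W(Q)\lesssim1$.

Since $\int_Q|u|^p\le h(Q)^p|Q|\le W(Q)$, the function $|u|^p\sum_{Q\in\mathcal A}\one_Q$ is integrable. Almost every $z\in K$ with $u(z)\ne0$ thus lies in only finitely many boxes of $\mathcal A$. If $Q$ is a minimal one, then $z\in Q\setminus\bigcup\mathcal C(Q)$, and in particular $Q$ is good. As $\dot u=0$ on $\{u=0\}$, we conclude from \eqref{eq:good} that
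\[
\int_K|\dot u|^p\le C_*\sum_{Q\in\mathcal A}W(Q)\lesssim1.
\]
This holds for every compact $K\subset O$, so $\p_tu=\dot u$ by \eqref{eq:dot}. Finally, $\Delta\phi(u)=\p_tu-f(u)$. The interior Calder\'on--Zygmund estimate for the Laplacian, applied for almost every $t$, bounds $D^2\phi(u)$ in $L^p(K)$.
\end{proof}

\section{The Cauchy problem and optimality}\label{sec:cauchy}

In this section we complete the proofs of Theorems \ref{thm:local} and \ref{thm:cauchy}.

\subsection{The global estimate}

Let $u$ be the mild solution of the porous medium equation with datum $u_0\in L^1(\R^d)$. For every $t_0>0$ it is a bounded weak solution in $(t_0,\infty)\times\R^d$ \cite[Chapter 9]{Va07}. We use the local smoothing estimate of B\'enilan, Crandall and Pierre \cite{BCP84}, see also \cite[Chapter 12]{Va07}. With $\lambda=\frac d{d(m-1)+2}$ and $N=\sup_{R\ge1}R^{-d-\frac2{m-1}}\int_{B_R}|u_0|$, it states that
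\begin{equation}\label{eq:BCP}
|u(t,x)|\le C(d,m)\,t^{-\lambda}N^{2\lambda/d}\qquad\text{for }|x|\le1,\quad 0<t\le c(d,m)N^{1-m}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:cauchy}]
Replacing $u$ by $T^{1/(m-1)}u(Tt,x)$, we may assume that $T=1$. We also assume that $u_0\ne0$. By \eqref{eq:BCP} there is $c_0>0$ such that $\sup_{R\ge1}R^{-d}\int_{B_R}|u_0|\le c_0$ implies $|u|\le1$ in $(\frac12,3)\times B_1$.

For $x_0\in\R^d$ let $r=r(x_0)>0$ be the solution of
\begin{equation}\label{eq:radius}
\sup_{R\ge r}R^{-d}\int_{B_R(x_0)}|u_0|=c_0r^{\frac2{m-1}}.
\end{equation}
It exists and is bounded uniformly in $x_0$, because the left-hand side is positive, continuous, non-increasing and at most $r^{-d}\|u_0\|_{L^1}$. The solution $r^{-2/(m-1)}u(t,x_0+rx)$ is bounded by $1$ in $(\frac12,3)\times B_1$. So \eqref{eq:local} gives
\[
\int_1^2\int_{B_{r/2}(x_0)}|\p_tu|^p\lesssim r^{d+\frac{2p}{m-1}}\lesssim\int_{B_{r/10}(x_0)}(\mathcal Mu_0)^p.
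\]
Here $\mathcal M$ is the Hardy--Littlewood maximal operator, and we used that $\mathcal Mu_0\gtrsim r^{2/(m-1)}$ on $B_r(x_0)$ by \eqref{eq:radius}.

By Vitali's covering lemma there are disjoint balls $B_{r(x_i)/10}(x_i)$ such that the balls $B_{r(x_i)/2}(x_i)$ cover $\R^d$. Therefore
\[
\int_1^2\int_{\R^d}|\p_tu|^p\lesssim\|\mathcal Mu_0\|_{L^p}^p\lesssim\|u_0\|_{L^p}^p.
\]
Since $u^{[m]}(t)\in L^p(\R^d)$ and $\Delta u^{[m]}=\p_tu$, the Calder\'on--Zygmund inequality gives the bound for $D^2u^{[m]}$.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of the optimality statements in Theorems \ref{thm:local} and \ref{thm:cauchy}]
Near $0$, let $U$ be the inverse of $\rho\mapsto\int_0^\rho\frac{\phi'(s)}{1-s}\dd s$. Then $\phi(U)'=1-U$, so $u=U(x_1-t)$ is a weak solution of $\p_tu=\Delta\phi(u)$. For $p=m/(m-1)$ and small $\delta>0$,
\[
\int_0^\delta|U'(s)|^p\dd s=\int_0^{U(\delta)}\Big(\frac{1-\rho}{\phi'(\rho)}\Big)^{\frac1{m-1}}\dd\rho\eqsim\int_0^{U(\delta)}\frac{\mathrm d\rho}\rho=\infty.
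\]
This completes the proof of Theorem \ref{thm:local}.

For the porous medium equation, $U$ is defined on $\R$ and $|U(s)|\lesssim(1+|s|)^{1/(m-1)}$. Let $u_n$ be the solution with datum $\eta(x/n)U(x_1)\in C_c(\R^d)$, where $\eta$ is a cut-off with $\eta=1$ near $0$. By \cite{BCP84}, solutions with data of growth $o(|x|^{2/(m-1)})$ are global, unique in their growth class, and stable under such truncations of the data. Thus $(u_n)$ is locally bounded and converges to $U(x_1-t)$ in $L^1_\loc((0,\infty)\times\R^d)$. By Lemma \ref{lem:compact} the convergence is locally uniform.

We apply Corollary \ref{cor:flat} at a point $z_0$ with $x_1=t=1$, which is a non-degenerate zero of the wave, and fix a large $n$. There is a cylinder $[t_1,t_2]\times B$ in the neighbourhood $N$ of $z_0$ such that $u_n(t_1,\cdot)\ge c>0>u_n(t_2,\cdot)$ on $B$. Suppose that $\p_tu_n\in L^p(N)$ with $p=m/(m-1)$, and let $E_j=N\cap\{2^{-j-1}<u_n<2^{-j}\}$. For large $j$ and almost every $x\in B$, the function $u_n(\cdot,x)$ passes through this whole range of values. Hence $\int_{E_j}|\p_tu_n|\gtrsim2^{-j}$, while $|E_j|\lesssim2^{-jm}$ by Corollary \ref{cor:flat}. H\"older's inequality gives
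\[
\int_{E_j}|\p_tu_n|^p\gtrsim2^{-jp}\,2^{jm(p-1)}=1.
\]
The sets $E_j$ are disjoint, so this contradicts $\p_tu_n\in L^p(N)$.
\end{proof}

\begin{thebibliography}{BDKS19}

\bibitem[AB79]{AB79} D.~G. Aronson and Ph.~B\'enilan. R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\R^N$. \emph{C. R. Acad. Sci. Paris S\'er. A-B}, 288:A103--A105, 1979.

\bibitem[B\'en83]{Be83} Ph.~B\'enilan. A strong regularity $L^p$ for solution of the porous media equation. In \emph{Contributions to Nonlinear Partial Differential Equations}, Res. Notes in Math. 89, pages 39--58. Pitman, 1983.

\bibitem[BC81]{BC81} Ph.~B\'enilan and M.~G. Crandall. Regularizing effects of homogeneous evolution equations. In \emph{Contributions to Analysis and Geometry}, pages 23--39. Johns Hopkins Univ. Press, 1981.

\bibitem[BCP84]{BCP84} Ph.~B\'enilan, M.~G. Crandall, and M.~Pierre. Solutions of the porous medium equation in $\R^N$ under optimal conditions on initial values. \emph{Indiana Univ. Math. J.}, 33:51--87, 1984.

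\bibitem[BG95]{BG95} Ph.~B\'enilan and R.~Gariepy. Strong solutions in $L^1$ of degenerate parabolic equations. \emph{J. Differential Equations}, 119:473--502, 1995.

\bibitem[BDKS19]{BDKS19} V.~B\"ogelein, F.~Duzaar, R.~Korte, and C.~Scheven. The higher integrability of weak solutions of porous medium systems. \emph{Adv. Nonlinear Anal.}, 8:1004--1034, 2019.

\bibitem[Caf89]{Ca89} L.~A. Caffarelli. Interior a priori estimates for solutions of fully nonlinear equations. \emph{Ann. of Math.}, 130:189--213, 1989.

\bibitem[CN13]{CN13} J.~Cheeger and A.~Naber. Lower bounds on Ricci curvature and quantitative behavior of singular sets. \emph{Invent. Math.}, 191:321--339, 2013.

\bibitem[CP82]{CP82} M.~G. Crandall and M.~Pierre. Regularizing effects for $u_t=\Delta\varphi(u)$. \emph{Trans. Amer. Math. Soc.}, 274:159--168, 1982.

\bibitem[DiB83]{DB83} E.~DiBenedetto. Continuity of weak solutions to a general porous medium equation. \emph{Indiana Univ. Math. J.}, 32:83--118, 1983.

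\bibitem[DiB93]{DB93} E.~DiBenedetto. \emph{Degenerate Parabolic Equations}. Springer, 1993.

\bibitem[EPL01]{EPL01} H.~J. Eberl, D.~F. Parker, and M.~C.~M. van Loosdrecht. A new deterministic spatio-temporal continuum model for biofilm development. \emph{J. Theor. Med.}, 3:161--175, 2001.

\bibitem[Ebm05]{Eb05} C.~Ebmeyer. Regularity in Sobolev spaces for the fast diffusion and the porous medium equation. \emph{J. Math. Anal. Appl.}, 307:134--152, 2005.

\bibitem[Ges21]{Ge21} B.~Gess. Optimal regularity for the porous medium equation. \emph{J. Eur. Math. Soc.}, 23:425--465, 2021.

\bibitem[GST20]{GST20} B.~Gess, J.~Sauer, and E.~Tadmor. Optimal regularity in time and space for the porous medium equation. \emph{Anal. PDE}, 13:2441--2480, 2020.

\bibitem[GS19]{GS19} U.~Gianazza and S.~Schwarzacher. Self-improving property of degenerate parabolic equations of porous medium-type. \emph{Amer. J. Math.}, 141:399--446, 2019.

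\bibitem[Hay89]{Ha89} K.~Hayasida. On the regularity properties for solutions of the Cauchy problem for the porous media equation. \emph{Proc. Amer. Math. Soc.}, 107:107--112, 1989.

\bibitem[KKV18]{KKV18} C.~Kienzler, H.~Koch, and J.~L. V\'azquez. Flatness implies smoothness for solutions of the porous medium equation. \emph{Calc. Var. Partial Differential Equations}, 57:Paper No.~18, 2018.

\bibitem[LSU68]{LSU68} O.~A. Lady\v{z}enskaja, V.~A. Solonnikov, and N.~N. Ural'ceva. \emph{Linear and Quasilinear Equations of Parabolic Type}. Amer. Math. Soc., 1968.

\bibitem[Lia20]{Li20} N.~Liao. A unified approach to the H\"older regularity of solutions to degenerate and singular parabolic equations. \emph{J. Differential Equations}, 268:5704--5750, 2020.

\bibitem[LS23]{LS23} N.~Lindemulder and S.~Sonner. Cauchy problem for singular-degenerate porous medium type equations: well-posedness and Sobolev regularity. arXiv:2312.01863, 2023.

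\bibitem[LWZ26]{LWZ26} J.~Liu, J.~Wang, and M.~Zhou. Free boundary regularity for the porous medium equation. arXiv:2610.25740, 2026.

\bibitem[Ott96]{Ot96} F.~Otto. $L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations. \emph{J. Differential Equations}, 131:20--38, 1996.

\bibitem[Sac83]{Sa83} P.~E. Sacks. Continuity of solutions of a singular parabolic equation. \emph{Nonlinear Anal.}, 7:387--409, 1983.

\bibitem[SZ98]{SZ98} P.~Sternberg and K.~Zumbrun. Connectivity of phase boundaries in strictly convex domains. \emph{Arch. Rational Mech. Anal.}, 141:375--400, 1998.

\bibitem[TT07]{TT07} E.~Tadmor and T.~Tao. Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs. \emph{Comm. Pure Appl. Math.}, 60:1488--1521, 2007.

\bibitem[V\'az07]{Va07} J.~L. V\'azquez. \emph{The Porous Medium Equation: Mathematical Theory}. Oxford Univ. Press, 2007.

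\end{thebibliography}

\end{document}
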